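\documentclass[12pt,twoside]{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}

\title[Minimal models for pseudoconvex spaces]
{Cone theorem and minimal models for pseudoconvex complex analytic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Projan}{Projan}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ld}{ld}
\DeclareMathOperator{\ddiv}{div}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{step}{Step}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{say}[thm]{}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We develop the minimal model program on normal complex spaces which
have a plurisubharmonic exhaustion function and a positive line bundle.
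No proper morphism to a base is given, and the space may have no
non-constant holomorphic functions. We prove the cone, contraction, and
basepoint-free theorems for kawamata log terminal pairs. When the
boundary or the log canonical divisor is big, we construct a good
minimal model or a Fano fibration of the whole non-compact space. In
particular, compact rational curves decide whether an adjoint bundle
has a metric of positive curvature.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Mori's theory explains the failure of positivity of the canonical bundle
of a projective variety by rational curves, and then removes these
curves by contractions and flips (see \cite{km} and \cite{bchm}).
It has been carried into complex analytic geometry in two directions.
For projective morphisms of complex spaces, the cone and contraction
theorem is due to Nakayama \cite{nakayama} for kawamata log terminal
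(klt) pairs and to Fujino \cite{f-cone} for arbitrary normal pairs.
The resulting minimal model program is developed in \cite{f-mmp},
\cite{lm}, and \cite{eh}. For compact K\"ahler spaces, see \cite{hx}
and \cite{hw}. In all of this work the space is compact, or is proper
over a base which is localized to a Stein space. Thus the spaces
treated are holomorphically convex.

The $L^2$ theory of the $\bar\partial$-operator works on the larger
class of pseudoconvex spaces. For pseudoconvex manifolds, Takayama
proved an effective freeness theorem for adjoint bundles \cite{t1}, and
showed that a negative canonical bundle forces holomorphic convexity
\cite{t2} (see also \cite{ohsawa}). The purpose of this paper is to show
that Mori's theory itself holds on pseudoconvex spaces. In this setting
the properness of a contraction is part of what has to be proved.

\begin{say}[Standard setting]\label{setting}
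A {\em pseudoconvex space} is a reduced complex space $X$ with a
continuous plurisubharmonic (psh) exhaustion function $\varphi$. Weakly
$1$-complete spaces are those for which $\varphi$ is smooth. We put
\[
X_c:=\{\varphi<c\},\qquad W_c:=\{\varphi\leq c\}.
\]
An $\mathbb R$-line bundle is {\em positive} if it has a smooth metric
with strictly psh local weights. It is {\em ample on} a compact set $W$
if it is positive on a neighborhood of $W$. If $A$ is ample on $W$, then
$L$ is called {\em nef on $W$} when $L+\varepsilon A$ is ample on $W$ for
every $\varepsilon>0$. This does not depend on $A$. A {\em curve} is
always irreducible and compact.
\end{say}

A space which is projective over a Stein space is pseudoconvex and has a
positive line bundle on each $X_c$. The following example shows how much
is lost in general.

\begin{ex}\label{example}
Let $X$ be the total space of a non-torsion flat unitary line bundle on an
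elliptic curve, with $\varphi=|\xi|^2$. Let $X^*$ be the complement of the
zero section, with $\varphi=(\log|\xi|)^2$. On both spaces the pull-back
$A$ of an ample line bundle is positive, and all holomorphic functions
are constant. The bundle $K_X$ is nef on every compact set, but no positive
multiple of it has a non-zero section. So abundance fails. The space $X^*$
contains no curves, while $-A$ is not nef on $W_0$, since the compact set
$W_0$ is foliated by Riemann surfaces and has no strictly psh function on a
neighborhood. So Kleiman's criterion fails.
\end{ex}

\subsection{Main theorems}
A {\em pair} $(X,\Delta)$ consists of a normal complex space $X$ of pure
dimension $n$ and an effective $\mathbb Q$-divisor $\Delta$ such that
$K_X+\Delta$ is $\mathbb Q$-Cartier.

\begin{thm}[Cone and contraction theorem]\label{main1}
Let $X$ be pseudoconvex, let $W=W_c$, and let $A$ be a line bundle which
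is ample on $W$. Let $(X,\Delta)$ be a klt pair or, more generally, a log
canonical pair such that $(X,\Delta_0)$ is klt for some $\Delta_0$.
\begin{itemize}
\item[(1)] For every $\delta>0$ there are finitely many rational curves
$C_1,\dots,C_r\subset W$ with
\[
0<-(K_X+\Delta)\cdot C_j\leq 2n
\]
and with the following property. Let $H$ be an $\mathbb R$-line bundle on
$X$ such that $H-\delta A$ is ample on $W$. Then $K_X+\Delta+H$ is nef
$($resp.~ample$)$ on $W$ if and only if its degree on every $C_j$ is
non-negative $($resp.~positive$)$.
\item[(2)] Let $H$ be an $\mathbb R$-line bundle which is ample on $W$, and
assume that $\alpha:=K_X+\Delta+H$ is nef on $W$. Then, for some $a>c$,
there is a projective surjective morphism $g\colon X_a\to Z$ with connected
fibers onto a normal space such that $\alpha=g^*\alpha_Z$ for a positive
$\mathbb R$-line bundle $\alpha_Z$. The function $\varphi$ descends to a
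psh function on $Z$, so $Z$ is again pseudoconvex.
\item[(3)] Let $L$ be a line bundle which is nef on $W$, and assume that
$pL-(K_X+\Delta)$ is ample on $W$ for some $p>0$. Then there is a
neighborhood of $W$ on which $mL$ is globally generated for every $m\gg0$.
\end{itemize}
\end{thm}

\begin{rem}
Statement (1) is the dual form of the cone theorem. Fix a finitely
generated group $\Gamma$ of line bundles containing $A$ and a multiple of
$K_X+\Delta$. Let $\mathcal N$ be the dual of the cone of elements of
$\Gamma\otimes\mathbb R$ which are nef on $W$. For $H\in\Gamma\otimes
\mathbb R$ as in (1), duality gives
\[
\mathcal N=\mathcal N_{K_X+\Delta+H\geq0}+\sum_{j=1}^r\mathbb R_{\geq0}[C_j].
\]
By Example \ref{example}, $\mathcal N$ can be larger than the closed cone
of curves.
\end{rem}

The second theorem concerns the whole of $X$, without shrinking.

\begin{thm}[Minimal models]\label{main2}
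Let $X$ be a connected pseudoconvex space with a positive line bundle $A$,
and let $(X,\Delta)$ be a klt pair. Put $D:=K_X+\Delta+\tau A$, where
$\tau\geq0$ is rational. If $\tau=0$, assume that $\Delta$ or $K_X+\Delta$
is big on every $X_c$. Then the $D$-minimal model program with scaling of
$A$ exists, and only finitely many of its steps modify any given compact
set. It yields a bimeromorphic contraction $X\dashrightarrow X'$ onto a
pseudoconvex space such that $(X',\Delta')$ is klt and one of the following
holds. Here $\Delta'$ and $D'$ are the transforms of $\Delta$ and $D$.
\begin{itemize}
\item[(i)] $($Good minimal model$)$. $D'$ is semiample on every $X'_c$.
\item[(ii)] $($Fano fibration$)$. There is a proper surjective morphism
$X'\to Z$ with connected fibers such that $\dim Z<n$ and $-D'$ is ample
over $Z$.
\end{itemize}
In both cases, the pull-back of $D$ minus the pull-back of $D'$ on a common
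resolution is effective and exceptional over $X'$.
\end{thm}

{\em Big} means $\mathbb Q$-linearly equivalent to $\varepsilon A+E$ with
$\varepsilon>0$ and $E$ effective. No $\mathbb Q$-factoriality is assumed or
asserted, and a step may contract a face rather than a ray.

For manifolds we obtain non-compact versions of Mori's theorem and of the
uniruledness of projective manifolds whose canonical bundle is not
pseudo-effective.

\begin{cor}\label{maincor}
Let $X$ be a connected pseudoconvex manifold of dimension $n$ with a
positive line bundle $A$.
\begin{itemize}
\item[(1)] If $K_X$ is not nef on $W_c$, then $W_c$ contains a rational
curve $C$ with $0<-K_X\cdot C\leq2n$.
\item[(2)] $K_X+(n+2)A$ is positive on $X$.
\item[(3)] Suppose that $X$ is not uniruled, that is, no dense open subset
of $X$ is contained in a union of rational curves. Then, for every $c$ and
every rational $\tau>0$, some positive multiple of $K_X+\tau A$ has a
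section on $X_c$ which is non-zero on each connected component.
\end{itemize}
\end{cor}

\begin{rem}
We do not treat arbitrary log canonical or non-log-canonical pairs, as
\cite{f-cone} does for projective morphisms. We also do not prove the
termination of arbitrary sequences of flips. The case in which $K_X+\Delta$
is merely pseudo-effective is left open as well. In view of Example
\ref{example}, the statement to expect there is the following one.
\end{rem}

\begin{conj}
Theorem \ref{main2} holds for $\tau=0$ without any bigness assumption if
``semiample'' in {\em(i)} is replaced by ``nef''.
\end{conj}

We now describe the proofs and the organization of the paper. The usual
analytic arguments rely on coherent direct images and on restriction to
general fibers, and neither is available here. Section \ref{sec2} contains
preliminaries. In Section \ref{sec3} we use an observation of Takayama
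\cite{t1}, \cite{t2}: a positive line bundle has infinite volume on every
non-compact subvariety. It follows that adjoint linear systems separate the
level sets of $\varphi$, and hence define proper maps. In Section
\ref{sec4} we prove a freeness criterion for klt pairs by the method of
Angehrn--Siu \cite{as}, following \cite{kollar} and \cite{t1}. In Section
\ref{sec5} we combine it with Diophantine approximation and show that a nef
adjoint class which is not ample vanishes on a curve of bounded degree. This
takes the place of the rationality theorem. Section \ref{sec6} adapts the
Kawamata--Shokurov method to prove the basepoint-free theorem.

For termination we bound Cartier indices along the program. In the
algebraic case such a bound is due to Han--Qi--Zhuang \cite{hqz}, and
Hashizume \cite{hashizume} combined it with lengths of extremal rays. It
rests on the theory of normalized volumes of algebraic singularities. In
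Section \ref{sec7} we prove the required inequality directly for analytic
germs, using ideas of Liu--Xu \cite{lx} and Xu--Zhuang \cite{xz}. Section
\ref{sec8} completes the proofs. Gluing the steps of a program with scaling,
as we do there, is an idea used in \cite{vp} and \cite{lm}.

All complex spaces are Hausdorff and second-countable. We use the
terminology of \cite{km}, and write $\ld(E)$ for the log discrepancy of a
divisor $E$ with respect to $(X,\Delta)$. A {\em bimeromorphic contraction}
is a bimeromorphic map, with graph proper over both spaces, whose inverse
contracts no divisor.

\section{Preliminaries}\label{sec2}

\begin{say}[Pseudoconvex spaces]
The sets $X_b$ with $b>c$ form a fundamental system of neighborhoods of
$W_c$. Closed subspaces of $X$, spaces proper over $X$, and unions of
connected components of $X_b$ are pseudoconvex. In the last case one uses
$1/(b-\varphi)$, but we continue to label the sublevel sets by the values
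of $\varphi$. By the maximum principle, $\varphi$ is constant on every
connected compact analytic subset.

We use the following standard facts without further comment. Log
resolutions by finitely many blow-ups exist over relatively compact open
sets, and Bertini's theorem holds there. A decreasing family of analytic
subsets of a fixed open set is stationary on each relatively compact subset.
Ampleness on a compact set is an open condition in any finite-dimensional
space of $\mathbb R$-line bundles, and is preserved by adding a nef or
globally generated one. If $g$ is projective, $H$ is $g$-ample, and $L$ is
ample on a compact set $K$, then $g^*L+\varepsilon H$ is ample on
$g^{-1}(K)$ for $0<\varepsilon\ll1$. In particular, finite pull-backs
preserve ampleness.
\end{say}

\begin{lem}\label{bishop}
Let $A$ be ample on $W_b$, let $U$ be a neighborhood of $W_b$, and let
$\Lambda>0$. The curves $C\subset W_b$ with $A\cdot C\leq\Lambda$ represent
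only finitely many homology classes in $U$. If $C_k\subset W_{c_k}$ are such
curves and $c_k$ decreases to $c$, then some non-zero effective $1$-cycle in
$W_c$ is homologous to infinitely many $C_k$.
\end{lem}

\begin{proof}
These curves lie in a compact set and have bounded area. By Bishop's
theorem they form a relatively compact subset of the space of cycles (see
\cite{bishop} and \cite{fujiki}), on which the homology class is locally
constant.
\end{proof}

\begin{say}[Quoted results]\label{quoted}
We need the following facts about analytic pairs.
\begin{itemize}
\item[(a)] For every point $x$, $(X,\Delta,\mathfrak m_x^{n+1})$ is not log
canonical at $x$ (see \cite[Lemma 2.3]{f-cone}).
\item[(b)] If a pair is log canonical but not klt at $x$, then there is a
log canonical center through $x$ which is normal at $x$ and is contained in
all the other centers through $x$ (\cite[Theorem 7.1]{f-cone}).
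\item[(c)] If $(X,\Delta)$ is log canonical, $g\colon X\to Z$ is projective,
and $-(K_X+\Delta)$ is $g$-ample, then every positive-dimensional component
of a fiber is covered by rational curves $C$ with
$0<-(K_X+\Delta)\cdot C\leq2n$ (\cite[Theorem 13.1]{f-cone}).
\item[(d)] If $(X,\Delta)$ is log canonical, $g$ is projective, and $A$ is a
$g$-ample line bundle, then $K_X+\Delta+(n+1)A$ is $g$-nef
(\cite[Corollary 1.5]{f-cone}).
\item[(e)] If $(X,\Delta)$ is klt and $g$ is projective, then
$\bigoplus_m g_*\mathcal O_X(\lfloor m(K_X+\Delta)\rfloor)$ is locally
finitely generated (\cite[Theorem 1.18]{f-mmp}).
\item[(f)] (Connectedness). Let $\pi\colon Y\to X$ be a projective
resolution and let $B$ be an $\mathbb R$-divisor with simple normal crossing
support such that $\pi_*B\geq0$ and $-(K_Y+B)$ is $\pi$-nef. Then the union
of the components of $B$ with coefficient $\geq1$ has connected intersection
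with each fiber.
\item[(g)] (Inversion of adjunction). If $S$ is a normal Cartier divisor, not
a component of $\Delta$, and $(S,\Delta|_S)$ is klt, then $(X,\Delta+S)$ is
purely log terminal near $S$.
\end{itemize}
The last two are \cite[Theorems 5.48 and 5.50]{km}. They are formal
consequences of the relative Kawamata--Viehweg vanishing theorem, whose
analytic version is in \cite{nakayama}.
\end{say}

The next lemma is a local form of the limit argument of \cite{as}. It will
be used in Sections \ref{sec4} and \ref{sec7}.

\begin{lem}\label{moving}
Let $(X,\Delta)$ be klt at $x$, and let $D\geq0$ be a $\mathbb Q$-Cartier
divisor such that $(X,\Delta+D)$ is log canonical at $x$. Let $V$ be an
irreducible germ at $x$ of dimension $d\geq1$ which is either $X$ or a log
canonical center of $(X,\Delta+D)$. For every $m\geq1$ there is an ideal
$I\subset\mathcal O_{X,x}$ containing $\mathcal I_V$, of colength
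$\binom{m+d-1}{d}$, such that $(X,\Delta+D+\lambda\ddiv f)$ is not log
canonical at $x$ whenever $0\neq f\in I$ and $\lambda>d/m$.
\end{lem}

\begin{proof}
Suppose first that $V\neq X$. On a log resolution $Y$, take a divisor $E$ of
log discrepancy zero for $(X,\Delta+D)$ which maps onto $V$. There is a
dense Zariski open subset $V^\circ$ of the smooth locus of $V$ with the
following property. Over each of its points lies a point of $E$ at which
$E\to V$ is a submersion, and which is on no other component of the
exceptional divisor or of the preimage of $\Delta+D$. Choose a holomorphic
map $p\colon T\to V$ from a disc with $p(0)=x$ and $p(t)\in V^\circ$ for
$t\neq0$.

Let $\mathfrak p\subset\mathcal O:=\mathcal O_{V\times T,(x,0)}$ be the ideal
of the graph of $p$, and let $\mathfrak p^{(m)}$ be its symbolic power. The
$\mathbb C\{t\}$-module $\mathcal O/\mathfrak p^{(m)}$ is finite and
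torsion-free. Its rank is $\binom{m+d-1}{d}$, because
$\mathcal O_{\mathfrak p}$ is regular of dimension $d$. Let $I$ be the
preimage in $\mathcal O_{X,x}$ of $\mathfrak p^{(m)}|_{t=0}$. It has the stated
colength. Every $f\in I$ extends to a function $F$ on $X\times T$ whose
restriction to $V\times T$ has multiplicity at least $m$ along the graph for
small $t\neq0$.

Assume that $(X,\Delta+D+\lambda\ddiv f)$ is log canonical at $x$. By
\ref{quoted} (g), for every $0<\eta<1$ the pair
\begin{equation}\label{total}
\bigl(X\times T,\ \Delta\times T+(1-\eta)(D\times T+\lambda\ddiv F)\bigr)
\end{equation}
is klt near $(x,0)$. Take a small $t_0\neq0$ and functions $y_1,\dots,y_d$ on
$X$ which restrict to coordinates on $V$ at $p(t_0)$. At a point of $E$ as
above, the $y_i$ and an equation $e$ of $E$ are part of a coordinate system.
Consider the monomial valuation on $Y\times T$ giving weight $m$ to $e$ and
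weight $1$ to each $y_i-y_i(p(t))$. Its value on $F$ is at least $m$. Hence its
log discrepancy for \eqref{total} is at most
\[
d+\eta m\ord_E(D)-(1-\eta)\lambda m.
\]
This number is therefore positive for every $\eta$, and $\lambda\leq d/m$
follows.

If $V=X$, we argue in the same way, with $V^\circ$ the smooth locus and with the
order of vanishing along the graph as the valuation.
\end{proof}

\section{$L^2$ estimates and properness}\label{sec3}

In Sections \ref{sec3}--\ref{sec6}, $X$ is pseudoconvex and, unless stated
otherwise, $(X,\Delta)$ is klt.

Put $X^\circ:=X\setminus(\Sing X\cup\Supp\Delta)$. Let $M$ be a line bundle
and let $h$ be a singular metric on $M-(K_X+\Delta)$. A section $s$ of $M$
then defines a measure $|s|_h^2$ on $X^\circ$. Locally
$|s|_h^2=|f|^2e^{-\psi}|\sigma\wedge\bar\sigma|^{1/r}$, where $f$ represents
$s$, $\sigma$ generates $r(K_X+\Delta)$, and $\psi$ is the weight of $h$. Let
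$\mathcal J(h)\subset\mathcal O_X$ be the ideal of those $f$ for which this
measure has locally finite mass on $X$, and let $\Sigma(h)$ be its zero set.
The klt condition says that $\Sigma(h)=\emptyset$ for smooth $h$.

\begin{lem}\label{L2}
Assume that the curvature of $h$ dominates a K\"ahler form $\omega$ near $W_c$.
Let $\tilde s$ be a smooth section of $M$ near $W_c$ such that
$|\bar\partial\tilde s|^2_{h,\omega}$ is integrable on $X_c^\circ$. Then for
every $k\geq0$ there is $s\in H^0(X_c,M)$ with
\begin{equation}\label{estimate}
\int_{X_c^\circ}|s-\tilde s|_h^2\,e^{-k\varphi}\leq
\int_{X_c^\circ}|\bar\partial\tilde s|^2_{h,\omega}\,e^{-k\varphi}.
\end{equation}
\end{lem}

\begin{proof}
Take a resolution $Y$ of a neighborhood of $W_c$ which is an isomorphism over
$X^\circ$. It has a K\"ahler form $\omega_Y$ near the closure of $Y_c$. Apply
Richberg's theorem (\cite{richberg}, \cite[I.5.21]{d-book}) to a continuous psh
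exhaustion of $Y_c$. We obtain a smooth exhaustion $\rho\geq1$ with
$2\rho\,i\partial\bar\partial\rho\geq-\omega_Y$. Then
$2\omega_Y+i\partial\bar\partial\rho^2$ is a complete K\"ahler metric on $Y_c$.
By \cite[Th\'eor\`eme 1.5]{demailly}, $X_c^\circ$ has a complete K\"ahler metric
too.

On such a manifold, \cite[Th\'eor\`eme 5.1]{demailly} solves
$\bar\partial u=\bar\partial\tilde s$, viewed as an equation for $(n,1)$-forms
with values in $M-K_X$, with the estimate \eqref{estimate} for
$s:=\tilde s-u$. The holomorphic section $s$ is locally square integrable on the
smooth locus of $X_c$. So it extends across $\Supp\Delta$ there, and then across
$\Sing X$ by normality.
\end{proof}

\begin{cor}\label{extension}
\begin{itemize}
\item[(1)] Under the curvature assumption of Lemma \ref{L2}, every section of
$M\otimes\mathcal O_X/\mathcal J(h)$ defined near $W_c$ lifts to $H^0(X_c,M)$.
\item[(2)] If $M-(K_X+\Delta)$ is ample on $W_c$ and $b<c$, then $H^0(X_c,M)$
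has dense image in $H^0(X_b,M)$.
\end{itemize}
\end{cor}

\begin{proof}
For (1), patch local holomorphic lifts by a partition of unity and take $k=0$.
For (2), let $s\in H^0(X_b,M)$ and $a<a'<b$. Take a cut-off function $\theta$
with compact support in $X_b$ and equal to one on $W_{a'}$. Apply Lemma \ref{L2}
to $\theta s$ with $h$ smooth. The resulting sections satisfy
$\int_{X_a^\circ}|s_k-s|_h^2\leq Ce^{-k(a'-a)}$. Thus $s_k\to s$ locally
uniformly on $X_a^\circ$, and hence on $X_a$ by the maximum principle.
\end{proof}

Cover $W_c$ by finitely many local embeddings $z$ with suitable cut-off
functions $\theta$. For $x\in W_c$ we get a function
\[
\rho_x:=(n+1)\,\theta\log|z-z(x)|^2,\qquad\theta=1\text{ near }x,
\]
which is smooth outside $x$ and satisfies
$i\partial\bar\partial\rho_x\geq-C\omega$ with $C$ independent of $x$. By
\ref{quoted} (a), $\Sigma(he^{-\rho_x})=\{x\}$ for smooth $h$.

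\begin{lem}[cf.~\cite{t1}]\label{infinite}
Let $A$ be a line bundle which is ample on $W_c$. For every $m\gg0$ the
following hold.
\begin{itemize}
\item[(1)] $H^0(X_c,mA)$ generates $mA$ and separates the points of $X_c$.
\item[(2)] If $V$ is a non-compact irreducible closed analytic subset of $X_c$,
then the image of $H^0(X_c,mA)$ in $H^0(V,mA)$ is infinite-dimensional.
\end{itemize}
\end{lem}

\begin{proof}
For $m\gg0$ there is a smooth metric $h$ on $mA-(K_X+\Delta)$ with curvature at
least $(2C+1)\omega$. Corollary \ref{extension} (1), applied to
$he^{-\rho_x-\rho_y}$, gives (1).

In (2), $\varphi$ is not constant on $V$, since its level sets are compact.
Choose $x\in V$ and $a<a'<\varphi(x)$ with $V\cap X_a\neq\emptyset$. Let
$\tilde s$ be a smooth section supported in $\{\varphi>a'\}$ which is a
holomorphic generator near $x$. Lemma \ref{L2} for $he^{-\rho_x}$ gives sections
$s_k$ with $s_k(x)=\tilde s(x)\neq0$ and $s_k\to0$ locally uniformly on $X_a$. On
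a finite-dimensional space of sections on $V$, the supremum over a small open
subset of $V\cap X_a$ is a norm. So if the image were finite-dimensional, we would
have $s_k(x)\to0$.
\end{proof}

\begin{lem}\label{levels}
Let $L$ be a line bundle which is globally generated on $X_c$, and assume that
$L-(K_X+\Delta)$ is ample on $W_c$. Let $b<c$ and $x,y\in X_b$ with
$\varphi(x)\neq\varphi(y)$. Then there is $s\in H^0(X_b,L)$ with $s(x)\neq0$ and
$s(y)=0$.
\end{lem}

\begin{proof}
We may assume that $x$ and $y$ lie in the same connected component of $X_c$, and
we work on this component, which is not compact. Take a line bundle $A$, ample on
$W_c$, which satisfies Lemma \ref{infinite} (2) with $m=1$. Choose $\varepsilon>0$
such that $L-(K_X+\Delta)-\varepsilon A$ is ample on $W_c$, and an integer
$k\geq(n+1)/\varepsilon$.

The sections of $A\otimes\mathfrak m_x^k\mathfrak m_y^k$ form a subspace of finite
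codimension in $H^0(X_c,A)$. By Lemma \ref{infinite} (2), every irreducible
component of their common zero set $B$ is compact. Hence $\varphi$ is locally
constant on $B$. Finitely many of these sections $s_1,\dots,s_l$ define $B$ near
$W_b$. Add $\varepsilon\log\sum|s_j|^2$ to a smooth strictly psh weight on
$L-(K_X+\Delta)-\varepsilon A$. This gives a metric $h$ with
\[
\{x,y\}\subset\Sigma(h)\subset B.
\]
The set $\Sigma(h)\cap\{\varphi=\varphi(x)\}$ is open and closed in $\Sigma(h)$.
Near this set, take a section of $L$ not vanishing at $x$. Near the rest of
$\Sigma(h)$, take zero. We conclude by Corollary \ref{extension} (1).
\end{proof}

\begin{thm}\label{proper}
Let $L_1,\dots,L_s$ be line bundles which are globally generated on a neighborhood
of $W_c$, and assume that $L_1-(K_X+\Delta)$ is ample on $W_c$. Let
$\alpha=\sum a_iL_i$ with all $a_i>0$. Then the conclusion of Theorem
\ref{main1} {\em(2)} holds for $\alpha$, and $-(K_X+\Delta)$ is $g$-ample.
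\end{thm}

\begin{proof}
Put $L:=\sum L_i$ and choose $c<a<b$ close to $c$. By Lemma \ref{levels} and
compactness, finitely many sections of $L$ define a holomorphic map $f$ from a
neighborhood of $W_b$ to $\mathbb P^N$ such that
$f(W_a)\cap f(\{\varphi=b\})=\emptyset$. Put
\[
\Omega:=\mathbb P^N\setminus f(\{\varphi=b\}),\qquad
X^\dag:=X_b\cap f^{-1}(\Omega)=W_b\cap f^{-1}(\Omega).
\]
Then $X^\dag$ is open, contains $W_a$, and is proper over $\Omega$. Let
$g\colon X^\dag\to Z^\dag$ be the first map of the Stein factorization. Its fibers
are compact and connected, so $\varphi=\varphi_Z\circ g$ for a continuous function
$\varphi_Z$.

Each $L_i$ has degree zero on the curves in the fibers of $g$. Thus
$-(K_X+\Delta)$ is $g$-ample and $g$ is projective. A germ of a holomorphic disc in
$Z^\dag$ lifts to $X^\dag$ after a finite base change, so $\varphi_Z$ is
subharmonic on every disc. It is therefore psh by \cite[Theorem 5.3.1]{fn}.

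The map defined by the sections of $L_i$ is constant on the fibers of $g$. Hence
$L_i=g^*L_{i,Z}$ with $L_{i,Z}$ globally generated. The sum $\sum L_{i,Z}$ is the
pull-back of $\mathcal O(1)$ under the finite map $Z^\dag\to\Omega$. It follows that
$\sum a_iL_{i,Z}$ is ample on $g(W_a)$. We put $Z:=\{\varphi_Z<a\}$.
\end{proof}

\section{A criterion for freeness}\label{sec4}

\begin{thm}\label{freeness}
Put $\gamma:=n(n+1)/2$. Let $M$ be a line bundle such that $N:=M-(K_X+\Delta)$ is
ample on $W_b$. Assume that $N^d\cdot V>\gamma^d$ for every compact irreducible
analytic subset $V\subset X_b$ of dimension $d\geq1$. Then $M$ is globally
generated on $X_c$ for every $c<b$.
\end{thm}

\begin{proof}
Fix $x\in X_c$. We work on the connected component of $X_{b'}$ containing $x$, where
$b'\in(c,b)$ is decreased finitely many times.

We construct effective $\mathbb Q$-divisors $D\sim_{\mathbb Q}tN$ such that
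$(X,\Delta+D)$ is log canonical at $x$ and
\[
t\leq\sum_{d<j\leq n}\frac j\gamma,\quad\text{with strict inequality if }d<n.
\]
Here $d$ is the dimension of the germ $V_x$ of the minimal log canonical center at
$x$. We start with $D=0$ and with the convention $V_x=X$.

Suppose that $d\geq1$. After decreasing $b'$, there is a log resolution over
$X_{b'}$. The image of a suitable stratum is an irreducible closed analytic subset
$V\subset X_{b'}$ having $V_x$ as a branch. We claim that, for some $k$, the image
of $H^0(X_{b'},kN)$ in $H^0(V,kN)$ has dimension greater than
$\binom{k\gamma+d}{d}$. If $V$ is not compact, this is Lemma \ref{infinite} (2). If
$V$ is compact, then by Lemma \ref{infinite} (1) finitely many sections of a multiple
of $N$ map $V$ injectively to a projective space. For large and divisible $k$, the
polynomials in these sections give a subspace of the image of dimension
$(N^d\cdot V)k^d/d!+O(k^{d-1})$. The claim follows from $N^d\cdot V>\gamma^d$.

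Take $I$ from Lemma \ref{moving} with $m=k\gamma+1$. By the claim, some section $s$
of $kN$ has its germ at $x$ in $I$ and does not vanish identically on $V$. By
\ref{quoted} (b), $s$ vanishes identically on no log canonical center through $x$. So
the log canonical threshold $\lambda$ of $\ddiv s$ with respect to $(X,\Delta+D)$ at
$x$ satisfies $0<\lambda\leq d/m$, and $\lambda k<d/\gamma$. The minimal center of
$(X,\Delta+D+\lambda\ddiv s)$ at $x$ lies in $V_x\cap\{s=0\}$, again by
\ref{quoted} (b). This completes the inductive step.

We finally reach $d=0$ and $t<1$. Let $\psi_D$ be the singular weight on $tN$ defined
by $D$, and let $\psi$ be a smooth strictly psh weight on $N$. For
$0<\eta\ll\eta'\ll1$, the weight
\[
(1-\eta)\psi_D+\bigl(1-(1-\eta)t\bigr)\psi+\eta'\rho_x
\]
defines a metric $h$ on $N$ whose curvature dominates a K\"ahler form near $W_c$, and
$x$ is an isolated point of $\Sigma(h)$. By Corollary \ref{extension} (1), some
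section of $M$ on $X_c$ does not vanish at $x$.
\end{proof}

\section{Curves of bounded degree}\label{sec5}

In this section, $A$ is a line bundle which is ample on $W_c$ and globally generated
near $W_c$. For $\delta>0$ we put
\[
\Lambda_0:=\max_{1\leq d\leq n}\gamma^d\delta^{1-d},\qquad
\Lambda:=\max\{\Lambda_0,2n\}/\delta.
\]
We call a curve $C$ {\em short} if $A\cdot C\leq\Lambda$. Let $H$ be an
$\mathbb R$-line bundle such that $H-\delta A$ is ample on $W_c$, and put
$\alpha:=K_X+\Delta+H$.

\begin{thm}\label{short}
If $\alpha$ is nef but not ample on $W_c$, then $\alpha\cdot C=0$ for some short
curve $C\subset W_c$.
\end{thm}

\begin{proof}
Assume that there is no such curve. We regard $K_X+\Delta$ and $H$ as elements of
$\mathbb R^\rho$ by writing them in terms of finitely many line bundles defined near
$W_c$. Choose $c_1>c$ and $\eta>0$ such that $A$ is ample on $W_{c_1}$ and globally
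generated near $W_{c_1}$, and such that $H+e-\delta A$ is ample on $W_{c_1}$ for all
$e\in\mathbb R^\rho$ with $\|e\|<\eta$.

After decreasing $c_1$, no short curve in $W_{c_1}$ has $\alpha$-degree zero.
Otherwise Lemma \ref{bishop} would give a sum of short curves in $W_c$ of total
$\alpha$-degree zero, and each of them would have degree zero because $\alpha$ is nef
on $W_c$. By Lemma \ref{bishop} again, there are constants $\kappa,\kappa'>0$ such that
\begin{equation}\label{gap}
|\alpha\cdot C|\geq\kappa,\qquad|(H+e)\cdot C|\leq\kappa'
\end{equation}
for all short curves $C\subset W_{c_1}$ and all $\|e\|<\eta$.

By Diophantine approximation (\cite[Lemma 3.7.7]{bchm}), $\alpha$ is a positive
$\mathbb R$-linear combination of line bundles
\[
M_i=q_i\alpha+e_i,\qquad\|e_i\|<\eta,\qquad(q_i-1)\kappa>\Lambda_0+\kappa'.
\]
Fix $i$ and put $N:=M_i-(K_X+\Delta)=(q_i-1)\alpha+H+e_i$. Then $N-\delta A$ is ample
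on $W_c$, and hence on $W_b$ for some $b\in(c,c_1)$.

Suppose that $N^d\cdot V\leq\gamma^d$ for a compact irreducible $V\subset X_b$ of
dimension $d\geq1$. Then
\[
N\cdot A^{d-1}\cdot V\leq\delta^{1-d}N^d\cdot V\leq\Lambda_0.
\]
Cutting $V$ by $d-1$ general members of $|A|$, we find a curve $C$ with
$0<\delta A\cdot C\leq N\cdot C\leq\Lambda_0$. This curve is short, so \eqref{gap}
gives $|N\cdot C|\geq(q_i-1)\kappa-\kappa'>\Lambda_0$, which is absurd. By Theorem
\ref{freeness}, $M_i$ is therefore globally generated near $W_c$.

Theorem \ref{proper} now gives $g\colon X_a\to Z$ with $\alpha=g^*\alpha_Z$ and
$\alpha_Z$ positive. Since $\alpha$ is not ample on $W_c$, some fiber of $g$ in $W_c$
has positive dimension. By \ref{quoted} (c), it contains a curve $C$ with
$\delta A\cdot C\leq H\cdot C=-(K_X+\Delta)\cdot C\leq2n$. This curve is short and has
$\alpha$-degree zero, contrary to our assumption.
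\end{proof}

\begin{cor}\label{kleiman}
The class $\alpha$ is ample $($resp.~nef$)$ on $W_c$ if and only if it is positive
$($resp.~non-negative$)$ on every short curve in $W_c$. If $\alpha$ is nef on $W_c$,
then it is nef on $W_{c'}$ for some $c'>c$.
\end{cor}

\begin{proof}
Suppose that $\alpha$ is not ample, and let $t\geq0$ be the smallest number such that
$\alpha+tA$ is nef. Then $\alpha+tA$ is not ample, and Theorem \ref{short} gives a
short curve with $\alpha\cdot C\leq0$. This proves the criterion for ampleness. Applied
to $\alpha+\varepsilon A$, it gives the criterion for nefness.

The criteria hold with the same $\Lambda$ on $W_{c'}$ for $c'$ close to $c$. If $\alpha$
were nef on no such $W_{c'}$, then Lemma \ref{bishop} would produce an effective
$1$-cycle in $W_c$ of negative $\alpha$-degree.
\end{proof}

\section{Non-vanishing and basepoint-free theorems}\label{sec6}

We put $W:=W_c$ and assume that it is not empty.

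\begin{thm}[Non-vanishing theorem]\label{nonvanishing}
Let $X$ be a pseudoconvex manifold and let $B$ be a $\mathbb Q$-divisor with simple
normal crossing support and coefficients $<1$. Let $L$ be a line bundle which is nef on
$W$, and assume that $pL-(K_X+B)$ is ample on $W$ for some integer $p>0$. Then, for every
$m\gg0$, $mL+\lceil-B\rceil$ has a section near $W$ whose germ at some point of $W$ is
non-zero.
\end{thm}

The inductive step is the following lemma, in which $B$ need not be effective.

\begin{lem}\label{xmethod}
Assume Theorem \ref{nonvanishing} in dimension $n-1$. Let $(X,B)$ be sub-klt, let $L$ be
a line bundle which is nef on $W$, and let $D\geq0$ be $\mathbb Q$-Cartier. Assume that
$pL-(K_X+B)$ and $pL-(K_X+B+D)$ are ample on $W$, and that the non-klt locus $S$ of
$(X,B+D)$ meets $W$. Let $\pi\colon Y\to X_b$ be a log resolution, where $b>c$, and write
$K_Y+B_Y=\pi^*(K_X+B)$. Then there are a prime divisor $F$ with $\pi(F)\subset S$ and a
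divisor $0\leq G\leq\lceil-B_Y\rceil$ not containing $F$ with the following property. For
every $m\gg0$, $m\pi^*L+G$ has a section near $\pi^{-1}(W)$ whose restriction to $F$ has a
non-zero germ at some point over $W$.
\end{lem}

\begin{proof}
Let $F_j$ be those components of the exceptional divisor, of $B_Y$, and of $\pi^*D$ which
meet $\pi^{-1}(W)$. The others disappear after shrinking. Write $B_Y=\sum b_jF_j$ and
$\pi^*D=\sum d_jF_j$. Choose small general rational numbers $\varepsilon_j>0$ such that
\[
\pi^*\bigl(pL-(K_X+B+tD)\bigr)-\sum\varepsilon_jF_j
\]
is ample on $\pi^{-1}(W)$ for $t=0,1$, and hence for all $t\in[0,1]$. Let $t$ be the
smallest number with $\max_j(b_j+td_j+\varepsilon_j)=1$. Then $0<t<1$, and the maximum is
attained at exactly one $F=F_j$. Since the $\varepsilon_j$ are small, $b_j+d_j\geq1$ for
this $j$, so $\pi(F)\subset S$. Put
\[
B':=B_Y+t\pi^*D+\sum\varepsilon_jF_j-F,\qquad G:=\lceil-B'\rceil.
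\]
For $m\geq p$,
\[
(m\pi^*L+G)-(K_Y+\{B'\})-F=m\pi^*L-(K_Y+F+B')
\]
is ample on $\pi^{-1}(W)$. Theorem \ref{nonvanishing} applies to $(F,B'|_F)$ and gives a
section of $(m\pi^*L+G)|_F$ for $m\gg0$. We lift it by Corollary \ref{extension} (1),
applied to the klt pair $(Y,\{B'\})$ on a sublevel set slightly larger than
$\pi^{-1}(W)$. The metric used is a positively curved smooth metric times the singular
metric defined by $F$, and its multiplier ideal is $\mathcal O_Y(-F)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nonvanishing}]
We use induction on $n$. Choose $b>c$ such that $N:=pL-(K_X+B)$ is ample on $W_b$, and
replace $X$ by a connected component of $X_b$ which meets $W$. If it is compact, then it is
projective and contained in $W$, and the statement is Shokurov's non-vanishing theorem
\cite[Theorem 3.4]{km}. Otherwise, by Lemma \ref{infinite} (2), a fixed multiple $kN$ has
non-zero sections $s$ vanishing to arbitrarily high order at a given point of $W$. We apply
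Lemma \ref{xmethod} with $D=\frac1{2k}\ddiv s$ and push the resulting section down to $X$.
\end{proof}

\begin{thm}[Basepoint-free theorem]\label{bpf}
Theorem \ref{main1} {\em(3)} holds for klt pairs.
\end{thm}

\begin{proof}
We may assume that $p$ is an integer. By Corollary \ref{kleiman}, there is $c_1>c$ such that
$L$ is nef and $pL-(K_X+\Delta)$ is ample on $W_{c_1}$. For $m\geq p$, let
$S_m\subset X_{c_1}$ be the base locus of $H^0(X_{c_1},mL)$. Corollary \ref{extension} (2)
shows that
\begin{equation}\label{runge}
\text{for $b<c_1$, every section of $mL$ on $X_b$ vanishes on $S_m\cap X_b$.}
\end{equation}

Take a log resolution $\pi\colon Y\to X_{c_1}$, write $K_Y+\Delta_Y=\pi^*(K_X+\Delta)$, and
let $E\geq0$ be exceptional with $-E$ $\pi$-ample. Apply Theorem \ref{nonvanishing} with
$B=\Delta_Y+\varepsilon E$ on each connected component of $Y$ meeting $\pi^{-1}(W)$. The
divisor $\lceil-B\rceil$ is effective and exceptional. So, by \eqref{runge}, $S_m$ is nowhere
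dense near $W$ for $m\gg0$.

Fix a prime number $l$ and $c_2\in(c,c_1)$. The sets $S_{l^k}\cap X_{c_2}$ decrease with $k$,
and so are equal to one set $S$ for $k\geq k_0$. Suppose that $S$ meets $W$. Take a
finite-dimensional subsystem of $|l^{k_0}L|$ whose base locus near $W$ is $S$, general
members $D_1,\dots,D_{2n+2}$ of it, and $D:=\frac12\sum D_i$. By Bertini's theorem and
\ref{quoted} (a), the non-klt locus of $(X,\Delta+D)$ near $W$ is $S$. We apply Lemma
\ref{xmethod} with $B=\Delta$ and with $p$ replaced by $p+(n+1)l^{k_0}$. Here $G$ is effective
and exceptional. Hence, for $k\gg0$, we get a section of $l^kL$ near $W$ which is non-zero at
a point of $S$. This contradicts \eqref{runge}.

Thus $l^kL$ is globally generated near $W$ for large $k$. Using two different primes, we obtain
the assertion for every $m\gg0$.
\end{proof}

\section{Cartier indices of analytic klt germs}\label{sec7}

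This section is local. The first lemma is a weak form of the summation formula for multiplier
ideals (see \cite{takagi}).

\begin{lem}\label{summation}
Let $(X,\Delta)$ be a klt germ, let $\mathfrak d_0,\dots,\mathfrak d_s$ be non-zero ideals, and
let $t>0$. If $(X,\Delta,(\sum\mathfrak d_j)^t)$ is klt, then
$(X,\Delta,\prod\mathfrak d_j^{t_j})$ is klt for some $t_j\geq0$ with $\sum t_j=t$.
\end{lem}

\begin{proof}
By induction it suffices to treat two ideals, provided that we allow an additional fixed product
of ideals with non-negative exponents. Take a log resolution of all the ideals, including
$\mathfrak d_0+\mathfrak d_1$. The divisors of $\mathfrak d_0+\mathfrak d_1$, $\mathfrak d_0$,
and $\mathfrak d_1$ are $P$, $P+P_0$, and $P+P_1$, where $P_0$ and $P_1$ are effective with
disjoint supports. The crepant boundary for $\mathfrak d_0^\lambda\mathfrak d_1^{t-\lambda}$ is
$B+\lambda P_0+(t-\lambda)P_1$, where the coefficients of $B$ are $<1$ by assumption.

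Let $T_i\subset[0,t]$ be the closed set of those $\lambda$ for which some component of $P_i$
meeting the central fiber has coefficient $\geq1$. By \ref{quoted} (f), $T_0$ and $T_1$ are
disjoint. Moreover $0\notin T_0$ and $t\notin T_1$. Since $[0,t]$ is connected, some $\lambda$
lies in neither set.
\end{proof}

\begin{thm}\label{index}
Let $(X,\Delta)$ be klt at $x$ and let $\eta>0$. Assume that for infinitely many $k$ there is a
vector subspace $V_k\subset\mathcal O_{X,x}$ with $\dim V_k\geq k^n/n!$ such that
$(X,\Delta+\frac\eta k\ddiv f)$ is log canonical at $x$ for all $0\neq f\in V_k$. Then every
$\mathbb Q$-Cartier Weil divisor has Cartier index at most $4(2n/\eta)^n$ at $x$.
\end{thm}

\begin{proof}
Let $r$ be the index, and let $(\tilde X,\tilde\Delta)$ be the index one cover. It is klt, it has
a single point $\tilde x$ over $x$, and log canonicity is preserved by pull-back
(\cite[Proposition 5.20]{km}). The group $\mu_r$ acts on $R:=\mathcal O_{\tilde X,\tilde x}$. Let
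$\mathcal V$ be the set of valuations $v=\ord_E/\ld(E)$, where $E$ is a divisor over $\tilde X$
with center $\tilde x$ and $\ld$ is taken for $(\tilde X,\tilde\Delta)$. Put
$\mathfrak a_\lambda(v):=\{f\in R\mid v(f)\geq\lambda\}$. We fix an integer $l\geq2$ and define
\[
\Phi(v):=2\int_0^l(l-\lambda)\dim R/\mathfrak a_\lambda(v)\,d\lambda,\qquad
\Phi_0:=\inf_{v\in\mathcal V}\Phi(v).
\]

\setcounter{step}{0}
\begin{step}
We bound $\Phi_0$. Lemma \ref{moving}, with $V=\tilde X$ and $m=nl$, gives an ideal $I$ of
colength $N_l:=\binom{nl+n-1}{n}$. Considering a general element of $I$, we see that its log
canonical threshold is at most $1/l$. So $v(I)\geq l$ for some $v\in\mathcal V$, and
$\Phi_0\leq l^2N_l$.
\end{step}

\begin{step}
We show that if $\Phi(v),\Phi(w)\leq\Phi_0+\frac14$, then
\begin{equation}\label{close}
\mathfrak a_\lambda(w)\subset\mathfrak a_{\lambda-1}(v)\quad\text{for all }\lambda\leq l.
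\end{equation}
Put $J:=\mathfrak a_l(v)\cap\mathfrak a_l(w)$. Choose $f_1,\dots,f_s\in R$ giving a basis of $R/J$
compatible with both filtrations. Put $a_j:=\min\{v(f_j),l\}$, $b_j:=\min\{w(f_j),l\}$, and
$m_j:=(a_j+b_j)/2$. These numbers are rational, and
\[
\Phi(v)=\sum(l-a_j)^2,\qquad\Phi(w)=\sum(l-b_j)^2.
\]
For a sufficiently divisible integer $q$, put $\mathfrak d_0:=J^{q/l}$, and
$\mathfrak d_j:=(f_j^{q/m_j})$ whenever $m_j>0$. Then $v(\mathfrak d_j)+w(\mathfrak d_j)\geq2q$
for every $j$. Hence, if $\sum t_j=1/q$, one of $v$ and $w$ has value $\geq1$ on
$\prod\mathfrak d_j^{t_j}$, and this product is not klt. By Lemma \ref{summation},
$(\sum\mathfrak d_j)^{1/q}$ is not klt. The ideal $\sum\mathfrak d_j$ has finite colength, so there
is $u\in\mathcal V$ with $u(\mathfrak d_j)\geq q$ for all $j$. In other words, $u(J)\geq l$ and
$u(f_j)\geq m_j$. Therefore
\[
\Phi_0\leq\Phi(u)\leq\sum(l-m_j)^2=\frac{\Phi(v)+\Phi(w)}2-\frac14\sum(a_j-b_j)^2.
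\]
It follows that $|a_j-b_j|\leq1$ for all $j$, which gives \eqref{close}.
\end{step}

\begin{step}
For each character $\chi$ of $\mu_r$, fix a non-zero eigenfunction $e_\chi\in R$. Log canonical
thresholds are positive, so there is a constant $\beta$ with $v(e_\chi)\leq\beta$ for all $\chi$
and all $v\in\mathcal V$. For $k$ as in the statement, put
$\lambda:=\lceil k/\eta+\beta\rceil+2$ and $l:=2\lambda$. Choose $v$ with
$\Phi(v)\leq\Phi_0+\frac14$. Since $\Phi$ is $\mu_r$-invariant, \eqref{close} shows that the
invariant ideal $\mathfrak b:=\sum_{g\in\mu_r}g\,\mathfrak a_\lambda(v)$ is contained in
$\mathfrak a_{\lambda-1}(v)$. Moreover,
\[
\dim R/\mathfrak b\leq\dim R/\mathfrak a_\lambda(v)\leq\Phi(v)/\lambda^2\leq4N_l+1.
\]
A non-zero element of $e_\chi V_k$ has $v$-value at most $k/\eta+\beta<\lambda-1$, so it does not
lie in $\mathfrak b$. As $\mathfrak b$ is the sum of its eigenspaces, $\bigoplus_\chi e_\chi V_k$
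injects into $R/\mathfrak b$. Thus $rk^n/n!\leq4N_l+1$. Letting $k\to\infty$, we obtain
$r\leq4(2n/\eta)^n$.\qedhere
\end{step}
\end{proof}

\section{Proof of the main theorems}\label{sec8}

\begin{proof}[Proof of Theorem \ref{main1}]
By Lemma \ref{infinite}, after replacing $A$ by a multiple and rescaling $\delta$, we may assume
that $A$ is globally generated near $W$. In (2) and (3) we may assume that $(X,\Delta)$ is klt.
Indeed, we can replace $\Delta$ by $(1-\varepsilon)\Delta+\varepsilon\Delta_0$ and absorb the
difference in the ample class. Then (3) is Theorem \ref{bpf}.

For (2), choose $\delta>0$ such that $H-\delta A$ is ample on $W$. Express $K_X+\Delta$ and $H$ in
terms of finitely many line bundles. By Lemma \ref{bishop} and Corollary \ref{kleiman}, nefness on
$W$ is defined near $\alpha$ by finitely many rational linear inequalities. Hence $\alpha$ is a convex
combination of nef $\mathbb Q$-line bundles $\alpha_i$ such that each $\alpha_i-(K_X+\Delta)$ is ample
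on $W$. By (3), suitable multiples $L_i$ of the $\alpha_i$ are globally generated near $W$. Now (2)
follows from Theorem \ref{proper}.

For (1), consider the rational curves $C\subset W$ with $0<-(K_X+\Delta)\cdot C\leq2n$ and
$A\cdot C\leq2n/\delta$. By Lemma \ref{bishop}, finitely many of them, $C_1,\dots,C_r$, represent all
their homology classes in a relatively compact neighborhood of $W$. Suppose that
$\alpha=K_X+\Delta+H$ is not ample on $W$. Let $t\geq0$ be the smallest number such that $\alpha+tA$
is nef on $W$. This class is not ample, so the morphism $g$ given by (2) has a positive-dimensional
fiber in $W$. Moreover, $-(K_X+\Delta)$ is $g$-ample. By \ref{quoted} (c), there is a rational curve
$C\subset W$ with $(\alpha+tA)\cdot C=0$ and
\[
0<\delta A\cdot C\leq(H+tA)\cdot C=-(K_X+\Delta)\cdot C\leq2n.
\]
Thus $\alpha\cdot C_j\leq0$ for some $j$. This proves the criterion for ampleness. The criterion for
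nefness follows by applying it to $\alpha+\varepsilon A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
In Steps \ref{s1}--\ref{s3} we work near $W=W_c$ and shrink freely. In Steps \ref{s1} and \ref{s2} we
assume that $\tau>0$. After replacing $A$ by a multiple and rescaling the parameters, we may assume that
finitely many sections of $A$ define an injective holomorphic map near $W$. We identify $A$ with a general
member of this linear system.

\setcounter{step}{0}
\begin{step}[Construction of the program]\label{s1}
Put $X_0:=X$, and let $t_{-1}$ be a large number. In this step and the next, the subscript $i$ counts the
steps of the program. Suppose that we have constructed a bimeromorphic contraction
$X\dashrightarrow X_i$ onto a pseudoconvex space, compatible with the functions $\varphi$, with the
following properties. The pair $(X_i,\Delta_i)$ is klt, the transform $A_i$ is $\mathbb Q$-Cartier, and
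\[
\alpha_i(t):=K_{X_i}+\Delta_i+tA_i
\]
is ample on $W_i:=\{\varphi\leq c\}\subset X_i$ for all $t$ slightly smaller than $t_{i-1}$, where
$t_{i-1}>\tau$. Put
\[
t_i:=\min\{t\geq\tau\mid\alpha_i(t)\text{ is nef on }W_i\}<t_{i-1}.
\]
For $t_i<t'<t_{i-1}$, the class $\alpha_i(t')$ is ample on $W_i$, and
\[
\alpha_i(t_i)=\Bigl(1-\frac{t_i}{t'}\Bigr)(K_{X_i}+\Delta_i)+\frac{t_i}{t'}\,\alpha_i(t').
\]
So Theorem \ref{main1} applies to a positive multiple of $\alpha_i(t_i)$. If $t_i=\tau$, then
$\alpha_i(\tau)$ is semiample near $W_i$ and we stop.

If $t_i>\tau$, then $\alpha_i(t_i)$ is not ample. It defines a contraction $g_i\colon X_i\to Z_i$ such that
$-(K_{X_i}+\Delta_i)$ and $A_i$ are $g_i$-ample. By \ref{quoted} (c), there is a curve $C_i\subset W_i$ with
\begin{equation}\label{length}
0<t_i\,A_i\cdot C_i=-(K_{X_i}+\Delta_i)\cdot C_i\leq2n.
\end{equation}
In particular, $t_i$ is rational. On each connected component of $X_i$, the map $g_i$ is either
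bimeromorphic or lowers the dimension. On components of the second kind we stop, and we set them aside.
Note that $-\alpha_i(\tau)$ is $g_i$-ample. On the remaining components we use \ref{quoted} (e) to define
the relative log canonical model
\[
X_{i+1}:=\Projan_{Z_i}\bigoplus_{m\geq0}(g_i)_*\mathcal O_{X_i}\bigl(\lfloor m(K_{X_i}+\Delta_i)\rfloor\bigr).
\]
It is projective over $Z_i$, and hence pseudoconvex. The map $X_i\dashrightarrow X_{i+1}$ is a
bimeromorphic contraction, and $K_{X_{i+1}}+\Delta_{i+1}$ is $\mathbb Q$-Cartier and ample over $Z_i$. On a
common resolution with projections $p$ and $q$, the divisor
\[
E_i:=p^*(K_{X_i}+\Delta_i)-q^*(K_{X_{i+1}}+\Delta_{i+1})
\]
is effective and $q$-exceptional. So $(X_{i+1},\Delta_{i+1})$ is klt. Since $\alpha_i(t_i)$ is the pull-back
of a positive $\mathbb Q$-line bundle on $Z_i$, the divisor $A_{i+1}$ is $\mathbb Q$-Cartier,
$\alpha_{i+1}(t)$ is ample on $W_{i+1}$ for $t$ slightly smaller than $t_i$, and
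\begin{equation}\label{negative}
p^*\alpha_i(t)-q^*\alpha_{i+1}(t)=(1-t/t_i)E_i.
\end{equation}
Thus the construction can be repeated.
\end{step}

\begin{step}[Termination]\label{s2}
General sections $s_0,\dots,s_n$ of $A$ define a holomorphic map $f$ from a neighborhood of $W$ to
$\mathbb P^n$ which has generic rank $n$ on each component. Write $K_X=f^*K_{\mathbb P^n}+Q$ with $Q\geq0$.
The effective divisor $\Delta+Q$ is $\mathbb Q$-Cartier. Hence there is a constant $\beta$ such that
$\ord_E(\Delta+Q)\leq\beta\ld(E)$ for every divisor $E$ over $X$ whose center meets $W$.

Let $P\neq0$ be a homogeneous polynomial of degree $k$. The pair $(\mathbb P^n,\frac1k\ddiv P)$ is log
canonical. The pull-back of a pluricanonical form with logarithmic poles has logarithmic poles, so
$(X,-Q+\frac1k\ddiv P(s))$ is sub-log-canonical. This means that
\[
\tfrac1k\ord_EP(s)\leq\ld(E)+\ord_E(\Delta+Q)\leq(1+\beta)\ld(E).
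\]
Fix a rational number $0<\eta\leq\min\{\tau,1/(1+\beta)\}$. Then $(X,\Delta+\frac\eta k\ddiv P(s))$ is log
canonical along $W$, and its log canonical class is $\alpha_0(\eta)$. By \eqref{negative} and the negativity
lemma, its discrepancies do not decrease in the program. So its transform on $X_i$ is log canonical along
$W_i$ for every $i$.

Let $x\in W_i$, and let $k$ be such that $kA_i$ is Cartier at $x$. The transforms of the sections $P(s)$ form
a subspace of $\mathcal O_{X_i,x}$ of dimension $\binom{k+n}{n}$ which satisfies the assumption of Theorem
\ref{index}. Choose $r_0$ such that $r_0(K_X+\Delta)$ is Cartier near $W$, and put
$N:=\lfloor4(2n/\eta)^n\rfloor!$. Then $Nr_0(K_{X_i}+\Delta_i)$ and $NA_i$ are Cartier near $W_i$ for every
$i$.

By \eqref{length}, $-(K_{X_i}+\Delta_i)\cdot C_i$ lies in $\frac1{Nr_0}\mathbb Z\cap(0,2n]$, and $A_i\cdot C_i$
lies in $\frac1N\mathbb Z\cap(0,2n/\tau]$. Therefore the $t_i$ belong to a finite set. Since they decrease
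strictly, the program stops after finitely many steps.
\end{step}

\begin{step}[The case $\tau=0$]\label{s3}
Near $W$, write $\Delta\sim_{\mathbb Q}\varepsilon A+E$ or $K_X+\Delta\sim_{\mathbb Q}\varepsilon A+E$ with
$E\geq0$. For a small rational $\zeta>0$, put $\Delta^\dag:=(1-\zeta)\Delta+\zeta E$ in the first case and
$\Delta^\dag:=\Delta+\zeta E$ in the second. Then $(X,\Delta^\dag)$ is klt near $W$, and
$K_X+\Delta^\dag+\zeta\varepsilon A$ is $\mathbb Q$-linearly equivalent to a positive multiple of $K_X+\Delta$.
We apply Steps \ref{s1} and \ref{s2} to $(X,\Delta^\dag)$ with $\tau$ replaced by $\zeta\varepsilon$.

Up to positive multiples, the scaled classes are the classes $K_X+\Delta+tA$ with $t\geq0$. Over each $Z_i$, both
$K_{X_i}+\Delta_i$ and $K_{X_i}+\Delta^\dag_i$ are $\mathbb Q$-linearly equivalent to negative multiples of $A_i$,
so they have the same relative log canonical model. Hence we obtain exactly the program for $(X,\Delta)$ described
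in Step \ref{s1}, now run down to $t=0$. In particular, it does not depend on $\Delta^\dag$.
\end{step}

\begin{step}[Gluing]
We undo the rescaling of $A$, so that the parameter $t$ has the same meaning for all $c$. Let $c<c'$. We claim
that, near $W_c$, the program for $W_{c'}$ is the program for $W_c$ with some isomorphisms inserted.

Suppose that the two programs agree near $W_c$ up to some stage, and let $t'\geq t$ be their next thresholds. If
$t'>t$, then the scaled class at $t'$ is ample on $\{\varphi\leq c\}$. So the step at $t'$ is an isomorphism near
this set. If $t'=t$, then the two contractions contract the same curves near this set, and hence agree there. The
relative log canonical model is local on the base. Finally, a contraction of a connected normal space lowers the
dimension if and only if it does so over any one non-empty open subset of its image. The claim follows by induction.

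For a connected component $U$ of a sublevel set $X_c$, let $t(U)$ be the threshold at which the program stops on $U$.
By the claim, $t(U)=t(U')$ whenever $U\subset U'$. Since $X$ is connected, any two such sets lie in a third. So
$t(U)=t_\infty$ does not depend on $U$. The outputs over the sets $X_c$ form an increasing system of open subspaces.
Their union is a normal space $X'$ on which $\varphi$ induces a psh exhaustion function, and $(X',\Delta')$ is klt.

If $t_\infty=\tau$, then (i) holds. If $t_\infty>\tau$, then the last contractions glue to a proper morphism as in
(ii). The final assertion of the theorem follows from \eqref{negative}.\qedhere
\end{step}
\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor}]
If $K_X$ is not nef on $W_c$, then neither is $K_X+2\delta A$ for small $\delta>0$. So (1) follows from Theorem
\ref{main1} (1).

For (2), let $t\geq0$ be the smallest number such that $K_X+tA$ is nef on $W_c$. If $t>0$, then Theorem \ref{main1}
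(2) gives a projective morphism contracting a curve $C$ with $(K_X+tA)\cdot C=0$. By \ref{quoted} (d), $t\leq n+1$.
Thus, for every positive integer $j$, $K_X+(n+2)A$ has a smooth strictly psh weight $\psi_j$ near $W_j$. Put
$\chi_1:=\psi_1$, and define
\[
\chi_{j+1}:=\max\bigl\{\chi_j,\ \psi_{j+1}+a_j(\varphi-j+\tfrac12)\bigr\}\quad\text{on }W_j.
\]
For $a_j\gg0$, this equals $\chi_j$ on $W_{j-1}$ and equals the second entry near $\{\varphi=j\}$. We extend it by the
second entry to a neighborhood of $W_{j+1}$. The limit of the $\chi_j$ is a continuous strictly psh weight on $X$,
which can be smoothed by Richberg's theorem.

For (3), apply Theorem \ref{main2} with $\Delta=0$. In case (ii), $X'$ is covered by rational curves by \ref{quoted}
(c), and their strict transforms show that $X$ is uniruled. So we are in case (i). A general section of a globally
generated multiple of $D'$ then gives the required section on $X_c$.
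\end{proof}

\end{document}
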